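\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
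\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Quasiregular ellipticity is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n \ge 10$, no algorithm decides whether a closed $n$-manifold with fundamental group $\Z^4$ is quasiregularly elliptic. More precisely, we assign to every counter machine a closed $n$-manifold $M$ which is quasiregularly elliptic if and only if the machine never halts. The same condition characterizes when $M$ is BLD-elliptic, when it is elliptic in the sense of Gromov, and when it receives a non-constant entire map with a quasiregular value in its image. All these manifolds are rationally equivalent to $\T^4 \times \S^{n-4}$, so the cohomological obstruction to quasiregular ellipticity vanishes on all their finite covers. None of them receives a map of non-zero degree from the torus.
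\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected, oriented Riemannian $n$-manifold, where $n \ge 2$. A map $f \in C(\R^n, M) \cap W^{1,n}_\loc(\R^n, M)$ is \emph{quasiregular} if there is a constant $K \ge 1$ for which
\begin{equation}\label{eq:qr}
	\abs{Df(x)}^n \le K J_f(x) \quad \text{for a.e.\ } x \in \R^n,
\end{equation}
and $M$ is \emph{quasiregularly elliptic} if it receives a non-constant quasiregular map from $\R^n$. For $n = 2$, these manifolds are the sphere and the torus. The problem of determining them in higher dimensions goes back to Gromov \cite{Gromov81} and Rickman \cite{Rickman}.

There are two main obstructions. By a theorem of Varopoulos \cite[Theorem X.5.1]{VSC}, the fundamental group of a quasiregularly elliptic $M$ has polynomial growth of order at most $n$. By a theorem of Heikkil\"a and Pankka \cite{HP}, which refines the bounds of Bonk and Heinonen \cite{BH} and Prywes \cite{Prywes}, the graded algebra $H^*(M; \R)$ embeds into $\wedge^* \R^n$. Manin and Prywes \cite{MP} deduced from these that $\pi_1(M)$ is virtually abelian. In dimension four, the two obstructions and the branched coverings of Piergallini and Zuddas \cite{PZ} give a classification up to homeomorphism \cite{HP, MP}.

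After passing to a finite cover, the general problem thus concerns manifolds with $\pi_1(M) \cong \Z^k$. One may hope to solve it by an algebraic criterion resembling the embedding theorem. In this article, we show that no effective criterion of any kind exists.

\begin{thm}\label{thm:undecidable}
Let $n \ge 10$. There is no algorithm which, given a triangulation of a closed, connected, oriented, smooth $n$-manifold $M$ and an isomorphism $\pi_1(M) \cong \Z^4$, decides whether $M$ is quasiregularly elliptic. This remains true if $M$ is known to be rationally equivalent to $\T^4 \times \S^{n-4}$.
\end{thm}

Here $M$ is \emph{rationally equivalent} to $\T^4 \times \S^{n-4}$ if some map $M \to \T^4 \times \S^{n-4}$ induces isomorphisms on $\pi_1$ and on $\pi_j \otimes \Q$ for all $j \ge 2$. In that case every finite cover of $M$ has the real cohomology algebra of $\T^4 \times \S^{n-4}$, which embeds into $\wedge^* \R^n$.

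It is essential in Theorem \ref{thm:undecidable} that the fundamental group is prescribed. Otherwise undecidability follows from that of the triviality problem for groups, as it does for many other properties of manifolds; see \cite{Weinberger}. In our examples, the difficulty lies in the torsion of the homology of the universal cover.

\subsection{Background on ellipticity and quasiregular values}

Our result also applies to three related classes of maps. A Lipschitz map $f \colon \R^n \to M$ has \emph{bounded length distortion}, or is \emph{BLD}, if $J_f$ is essentially bounded below by a positive constant; see \cite{MV}. If such a map exists, then $M$ is \emph{BLD-elliptic}. Next, $M$ is \emph{Gromov-elliptic} \cite[2.41]{GromovMS} if there is a Lipschitz map $f \colon \R^n \to M$ with
\begin{equation}\label{eq:elliptic}
	\limsup_{r \to \infty} \frac{1}{r^n} \int_{\B^n_r} f^* \vol_M > 0.
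\end{equation}
Finally, following Kangasniemi and Onninen \cite{KO}, we say that a map $f \in C(\R^n, M) \cap W^{1,n}_\loc(\R^n, M)$ has a \emph{quasiregular value} at $y_0 \in M$ if
\begin{equation}\label{eq:qrvalue}
	\abs{Df(x)}^n \le K J_f(x) + \dist^n(f(x), y_0) \Sigma(x) \quad \text{for a.e.\ } x \in \R^n.
\end{equation}
We always require here that $K \ge 1$ and that $\Sigma \in L^1(\R^n) \cap L^{1+\eps}_\loc(\R^n)$ for some $\eps > 0$. Heikkil\"a and Kangasniemi \cite{HK} recently extended the embedding theorem to non-constant maps with a quasiregular value in their image. Their limiting procedure is the analytic starting point of this article.

Theorem \ref{thm:undecidable} is a consequence of the following statement. We recall counter machines in Section \ref{subsect:machines}.

\begin{thm}\label{thm:main}
Let $n \ge 10$. There is an algorithm which assigns to every counter machine $\cA$ a triangulation of a closed, connected, oriented, smooth $n$-manifold $M_\cA$ and an isomorphism $\pi_1(M_\cA) \cong \Z^4$, so that the following conditions are equivalent:
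\begin{enumerate}[label=(\roman*)]
	\item \label{it:halt} $\cA$ never halts;
	\item \label{it:bld} $M_\cA$ is BLD-elliptic;
	\item \label{it:qr} $M_\cA$ is quasiregularly elliptic;
	\item \label{it:value} some non-constant map $\R^n \to M_\cA$ has a quasiregular value in its image;
	\item \label{it:gromov} $M_\cA$ is Gromov-elliptic.
\end{enumerate}
Moreover, $M_\cA$ is rationally equivalent to $\T^4 \times \S^{n-4}$, and every map $\T^n \to M_\cA$ has degree zero.
\end{thm}

If $\cA$ halts, then $M_\cA$ is not elliptic in any of these senses, although it is rationally indistinguishable from an elliptic manifold. This should be compared with the rational invariance of Gromov-ellipticity for nilpotent manifolds \cite{MP}. The only torsion obstruction recorded in \cite{MP} is that of Gromov \cite[2.45]{GromovMS}, which requires $\pi_1(M)$ to have the maximal rank $n$; see also \cite{LP}.

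If $\cA$ does not halt, then $M_\cA$ is quasiregularly elliptic but is not dominated by the torus. Gromov-elliptic manifolds of this kind were found by Berdnikov, Guth, and Manin \cite[Remark 5.2]{BGM}, and Manin and Young \cite{MY} have constructed further aperiodic maps satisfying \eqref{eq:elliptic}. In contrast, all the quasiregular examples surveyed in \cite{MP} come from maps which factor through a torus. It turns out that no list of model manifolds can take over this role of the torus.

\begin{cor}\label{cor:models}
Let $n \ge 10$. For every recursively enumerable family of triangulated, closed, quasiregularly elliptic $n$-manifolds, there is a closed, quasiregularly elliptic $n$-manifold which receives no map of non-zero degree from any member of the family.
\end{cor}

One may also let $\cA$ search for a contradiction in the axioms ZFC of set theory. If ZFC is consistent, then $M_\cA$ is quasiregularly elliptic, but this cannot be proven in ZFC.

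\subsection{Sections of the universal cover}

Theorem \ref{thm:main} rests on a necessary and a sufficient condition for ellipticity. Let $X$ be a closed manifold or a finite complex with $\pi_1(X) \cong \Z^k$, where $k \ge 1$. We identify $\pi_1(X)$ with a lattice $\Gamma \subset \R^k$, fix a Lipschitz map $X \to \R^k/\Gamma$ inducing this identification, and denote its lift to the universal covers by
\[
	u \colon \tX \to \R^k.
\]
A \emph{Lipschitz section} of $\tX$ is a Lipschitz map $s \colon \R^k \to \tX$ for which $\abs{u(s(x)) - x}$ is bounded. We say that $\tX$ has \emph{asymptotic sections} if there are radii $R_j \to \infty$ and continuous maps $s_j \colon \overline{\B}{}^k_{R_j} \to \tX$ with
\[
	\lim_{j \to \infty} \frac{1}{R_j} \max_{\abs{x} \le R_j} \abs{u(s_j(x)) - x} = 0.
\]
Neither notion depends on the choice of the map $X \to \R^k/\Gamma$.

\begin{thm}\label{thm:obstruction}
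Let $M$ be a closed, connected, oriented Riemannian $n$-manifold with $\pi_1(M) \cong \Z^k$, where $1 \le k < n$. Suppose that $M$ is Gromov-elliptic, or that some non-constant map $\R^n \to M$ has a quasiregular value in its image, or that $M$ receives a map of non-zero degree from a closed quasiregularly elliptic manifold. Then $\tM$ has asymptotic sections.
\end{thm}

\begin{thm}\label{thm:construction}
Let $M$ be a closed, connected, oriented Riemannian $n$-manifold with $\pi_1(M) \cong \Z^k$, where $n \ge 6$ and $n > 2k \ge 2$. If $\tM$ has the rational homology of $\S^{n-k}$ and has a Lipschitz section, then $M$ is BLD-elliptic.
\end{thm}

\subsection{Methods used in the proofs}

The embedding theorem is proven by taking weak limits of normalized pull-backs of forms, which loses all torsion information. For Theorem \ref{thm:obstruction}, we use the limit only to locate a good $k$-dimensional slice, and then keep the restriction of the original map to that slice. Related blow-down arguments appear in \cite[2.45]{GromovMS} and \cite{LDP}.

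A class in $H^2(\tM; \Z/3)$ which is supported near a $2$-plane in $\R^4$ evaluates on a section to an element of $\Z/3$. Relations between cup products of such classes then become quadratic equations for these values. The equations are very restricted, since two values can be multiplied only if their planes are transversal. We show that they can nevertheless force their solutions to follow the $2$-adic valuation, and we use two valuations as the counters of a machine. Placing a computation inside a forced hierarchy is the classical method of Berger \cite{Berger}. The idea of forcing $p$-adic structure by constraints on linear forms, and of computing on pairs of valuations, is due to Greenfeld and Tao \cite{GT1, GT2}. They can impose arbitrary pointwise constraints, which are not available to us, and our equations are different from theirs.

For Theorem \ref{thm:construction}, we turn a map $\R^k \times \T^{n-k} \to \tM$ of positive degree into a branched covering of bounded geometry. We have isolated this step as Proposition \ref{prop:branched}. For branched coverings in prescribed homotopy classes in dimension three, see Edmonds \cite{Edmonds} and Berstein and Edmonds \cite{BE}. Our proof uses local versions of Alexander's construction \cite{Alexander} and of Montesinos' description of surgery by double covers \cite{Montesinos}.

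\subsection{The organization of this paper}

Section \ref{sect:prelims} contains preliminaries, and Theorem \ref{thm:obstruction} is proven in Section \ref{sect:obstruction}. In Section \ref{sect:systems}, we translate counter machines into quadratic equations. In Section \ref{sect:main}, we translate the equations into manifolds, and deduce Theorems \ref{thm:undecidable} and \ref{thm:main} and Corollary \ref{cor:models}. Section \ref{sect:construction} reduces Theorem \ref{thm:construction} to Proposition \ref{prop:branched}, which is proven in Section \ref{sect:branched}.

\section{Preliminaries}\label{sect:prelims}

We write $\B^n_r$ for the open ball of radius $r$ about the origin, and $D^n$ for a closed piecewise linear (PL) $n$-ball. We use standard PL topology as in \cite{RS}, and the rational Hurewicz theorem and related results of Serre \cite{Serre}.

\subsection{Limits of normalized pull-backs}

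We require two results of \cite{HK}. The first one is \cite[Proposition 1.4]{HK}; for quasiregular maps, it is due to Bonk and Heinonen \cite{BH}.

\begin{prop}\label{prop:energy}
Let $M$ be a closed, connected, oriented Riemannian $n$-manifold which is not a rational cohomology sphere. If a non-constant map $f \colon \R^n \to M$ has a quasiregular value in its image, then $\int_{\R^n} \abs{Df}^n = \infty$.
\end{prop}

The second one is \cite[Proposition 3.1 (i)]{HK}, applied to the pull-backs $F_j^*$.

\begin{prop}\label{prop:limit}
Let $M$ be as in Proposition \ref{prop:energy}, and let $F_j \in C(\B^n_2, M) \cap W^{1,n}(\B^n_2, M)$ satisfy $\int_{\B^n_2} \abs{DF_j}^n \le A_j$, where $A_j \to \infty$. After passing to a subsequence, there is a graded homomorphism of algebras
\[
	L \colon H^*(M; \R) \to \bigoplus_{l=0}^n L^{n/l}(\wedge^l T^* \B^n_2)
\]
such that $A_j^{-l/n} F_j^* \omega$ converges to $L([\omega])$ in the sense of distributions for every smooth closed $l$-form $\omega$ on $M$.
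\end{prop}

\subsection{Uniform PL topology}\label{subsect:uniform}

Our branched coverings are not periodic, so we work in the PL category of bounded geometry; compare \cite{Attie}. A simplicial complex has \emph{bounded geometry} if the number of simplices at a vertex is bounded. We give it the length metric in which all simplices are regular with unit edges. A subdivision is \emph{uniform} if the simplices are subdivided in only finitely many different ways. A map is \emph{uniform} if it is simplicial for some uniform subdivisions and the preimages of simplices have bounded diameter. A family of compact polyhedra is \emph{uniform} if its members are subcomplexes of one uniform subdivision and have bounded diameter and bounded overlap. Throughout, \emph{bounded} means bounded independently of the location.

We repeatedly use the following \emph{locality principle}. Consider a construction made of steps which are indexed by a uniform family. Suppose that for some $R$ fixed in advance, each step inspects and alters the data only within distance $R$ of its index, and can be performed whatever the outcome of the previous steps. Then the construction can be performed so that uniform data yield a uniform result. Indeed, we may color the indices with finitely many colors so that indices of one color are far apart compared to $R$, and treat one color at a time. In each round, only finitely many finite configurations occur up to simplicial isomorphism, and we make the same choice for isomorphic configurations.

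In particular, general position, regular neighborhoods of uniform families, and isotopies supported in such neighborhoods can all be taken to be uniform. Also, a Lipschitz map has a simplicial approximation after finitely many barycentric subdivisions.

\subsection{Counter machines}\label{subsect:machines}

A \emph{counter machine} has two counters with values in $\Z_{\ge 0}$ and finitely many states, among them an initial state $s_0$ and a halting state $s_*$. Every state $s \ne s_*$ carries an instruction which refers to one of the counters and has one of the following forms:
\begin{enumerate}[label=(\alph*)]
	\item increase the counter by one and go to the state $s'$;
	\item if the counter is positive, decrease it by one and go to $s'$; otherwise go to $s''$.
\end{enumerate}
A \emph{configuration} is a triple $(s, a, b)$ consisting of a state and the values of the counters. The machine \emph{halts} if it reaches $s_*$ from $(s_0, 0, 0)$. By a theorem of Minsky \cite[Chapter 14]{Minsky}, the set of machines which never halt is not recursively enumerable.

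\section{Proof of Theorem \ref{thm:obstruction}}\label{sect:obstruction}

We first reduce the three hypotheses of the theorem to a single local one.

\begin{lemma}\label{lem:sequence}
Under the assumptions of Theorem \ref{thm:obstruction}, there are maps $F_j \in C(\B^n_2, M) \cap W^{1,n}(\B^n_2, M)$, numbers $A_j \to \infty$, and $\eta \in C^\infty_0(\B^n_2)$ with
\begin{equation}\label{eq:sequence}
	\int_{\B^n_2} \abs{DF_j}^n \le A_j \quad \text{and} \quad
	\liminf_{j \to \infty} \frac{1}{A_j} \abs{\int_{\B^n_2} \eta F_j^* \vol_M} > 0.
\end{equation}
\end{lemma}
\begin{proof}
We take $0 \le \eta \le 1$ with $\eta \equiv 1$ on $\B^n_1$. If a Lipschitz map $f$ satisfies \eqref{eq:elliptic}, we let $F_j(x) = f(r_j x)$ and $A_j = C r_j^n$ for suitable $r_j \to \infty$. Then \eqref{eq:sequence} holds if $\eta$ is supported close enough to $\B^n_1$.

Suppose then that $f$ is non-constant and satisfies \eqref{eq:qrvalue} with $y_0 \in f(\R^n)$. We argue as in \cite[Section 3]{HK}. Let $\Sigma' = (\diam M)^n \abs{\Sigma}$, and let $\mu$ be the measure with density $K J_f + \Sigma' \ge \abs{Df}^n$. Since $H^1(M; \R) \ne 0$, Proposition \ref{prop:energy} gives $\mu(\R^n) = \infty$. By Rickman's Hunting Lemma \cite[Lemma 3.3]{HK}, there are balls $B_j$ with $j \le \mu(2B_j) \le C(n) \mu(B_j)$. Let $F_j$ be $f\vert_{2B_j}$ rescaled to $\B^n_2$, and let $A_j = \mu(2B_j)$. Then \eqref{eq:sequence} follows from
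\[
	K \int_{\B^n_2} \eta F_j^* \vol_M \ge \mu(B_j) - \int_{\R^n} \Sigma'.
\]

Finally, let $g \colon N \to M$ be a smooth map of non-zero degree with $N$ quasiregularly elliptic. Then $H^1(N; \R) \ne 0$, so the previous argument gives maps $F_j$ into $N$. We have $g^* \vol_M = c \vol_N + d\tau$ with $c \ne 0$, and
\[
	\abs{\int_{\B^n_2} \eta F_j^* d\tau} = \abs{\int_{\B^n_2} d\eta \wedge F_j^* \tau} \le C A_j^{(n-1)/n}.
\]
Thus the maps $g \circ F_j$ satisfy \eqref{eq:sequence} with a constant multiple of $A_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
We may assume that $u$ is smooth. The differentials of its coordinates descend to closed forms $\theta_1, \dots, \theta_k$ on $M$, whose classes are a basis of $H^1(M; \R)$. We apply Proposition \ref{prop:limit} to the maps of Lemma \ref{lem:sequence}. By \eqref{eq:sequence}, the form $L([\vol_M])$ is non-zero on a set of positive measure. By Poincar\'e duality, there are classes $c_l$ with $[\theta_i] \wedge c_l = \delta_{il} [\vol_M]$. Since $L$ is multiplicative, the covectors $L([\theta_1]), \dots, L([\theta_k])$ are linearly independent a.e.\ on this set.

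Let $\widetilde{F}_j$ be lifts of $F_j$ for which the mean values of $u \circ \widetilde{F}_j$ are bounded, and let $u_j = A_j^{-1/n} u \circ \widetilde{F}_j$. The maps $u_j$ are bounded in $W^{1,n}(\B^n_2, \R^k)$, so a subsequence converges in $L^n$ to a Sobolev map $u_\infty$. The differentials of the coordinates of $u_\infty$ are the forms $L([\theta_i])$. After permuting the coordinates of $\R^n$, we may hence assume that the derivative of $u_\infty$ in the directions of $\R^k \times \{0\}$ is invertible on a set of positive measure.

We pass to a subsequence which converges in $L^n$ on almost every slice $S = \B^n_2 \cap (\R^k \times \{z\})$. By Fatou's lemma, the $W^{1,n}(S)$-norms of $u_j$ have a finite lower limit for almost every $S$. By Fubini's theorem, we can choose $S$ with both of these properties so that $u_\infty\vert_S$ has an invertible weak derivative on a set of positive measure. Since $k < n$, a further subsequence of $u_j\vert_S$ converges uniformly to a representative of $u_\infty\vert_S$, and this representative is differentiable almost everywhere. Let $x_0 \in S$ be a point at which it has an invertible derivative $T$.

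Given $\eps > 0$, we fix $r > 0$ such that $\abs{u_\infty(x_0 + T^{-1}x) - u_\infty(x_0) - x} \le \eps r$ when $\abs{x} \le r$. Let $R_j = r A_j^{1/n}$, let $\gamma_j \in \Gamma$ be a lattice point nearest to $-A_j^{1/n} u_\infty(x_0)$, and define
\[
	s_j(x) = \gamma_j \cdot \widetilde{F}_j \bigl(x_0 + A_j^{-1/n} T^{-1} x\bigr) \quad \text{for } \abs{x} \le R_j.
\]
Then $\abs{u(s_j(x)) - x} \le 2 \eps R_j$ for all large $j$. As $\eps$ is arbitrary, the claim follows.
\end{proof}

\section{Bilinear systems simulate counter machines}\label{sect:systems}

In this section and the next one, we let $\F = \Z/3$ and $\Gamma = 4\Z^4$. A \emph{bilinear system} $\cS$ consists of a finite set $I$, a subset $I_0 \subset I$, rational linear $2$-planes $H_i \subset \R^4$ for $i \in I$, and finitely many equations of the form
\begin{equation}\label{eq:system}
	\sum_{i, j \in I} c_{ij} x_i(v) x_j(v) = 0 \quad \text{for all } v \in E.
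\end{equation}
In each equation, $E \subset \Z^4$ is a coset of $\Gamma$, and the coefficient $c_{ij} \in \F$ vanishes unless $H_i \cap H_j = \{0\}$. A \emph{solution} is a family of functions $x_i \colon \Z^4 \to \F$ satisfying the equations, such that $x_i$ is constant on every set $(v + H_i) \cap \Z^4$, and $x_i \equiv 1$ for $i \in I_0$. A solution is \emph{periodic} if it is invariant under a subgroup of finite index in $\Gamma$.

\begin{prop}\label{prop:system}
There is an algorithm which assigns to every counter machine $\cA$ a bilinear system $\cS_\cA$ that has a solution if and only if $\cA$ never halts. The system $\cS_\cA$ has no periodic solutions.
\end{prop}

\subsection{Forcing the $2$-adic valuation}

Let $\Z_2$ denote the $2$-adic integers and $\nu$ the $2$-adic valuation. We define linear forms in $v = (v_1, v_2)$ by
\[
	\alpha_1 = v_1, \quad \alpha_2 = v_2, \quad \alpha_3 = v_1 + v_2, \qquad \beta_1 = v_2, \quad \beta_2 = \beta_3 = v_1.
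\]
Each pair $(\alpha_i, \beta_i)$ is a basis of the integral forms. Let
\[
	L_{i,j} = \alpha_i + 2j\beta_i \quad \text{for } i \in \{1, 2, 3\} \text{ and } j \in \{-1, 0, 1, 2\}.
\]
We consider twelve unknown functions $x_{i,j} \colon \Z \to \F$, and in the equations below, $x_{i,j}$ stands for $x_{i,j}(L_{i,j} v)$. With $Q(z_1, \dots, z_6) = \sum_{l < m} z_l z_m$, we require for all $v \in \Z^2$ that
\begin{align}
	Q(x_{1,j_1}, x_{1,j_1+1}, x_{2,j_2}, x_{2,j_2+1}, x_{3,j_3}, x_{3,j_3+1}) &= 2, \label{eq:A}\\
	Q(x_{i,-1}, x_{i,1}, x_{i,0}, x_{i,2}, -x_{i',0}, -x_{i'',0}) &= 2, \label{eq:B}
\end{align}
whenever $j_1, j_2, j_3 \in \{-1, 0, 1\}$ and $\{i, i', i''\} = \{1, 2, 3\}$. We also require that
\begin{equation}\label{eq:C}
	x_{i,j}(t) = (-1)^{\nu(t)} \quad \text{for } t \notin 4\Z.
\end{equation}

\begin{lemma}\label{lem:valuation}
For every solution of \eqref{eq:A}--\eqref{eq:C}, there is a $c \in 4\Z_2^2$ such that
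\begin{equation}\label{eq:model}
	x_{i,j}(t) = (-1)^{\nu(t - L_{i,j} c)} \quad \text{whenever } t \ne L_{i,j} c.
\end{equation}
Conversely, if $c \in 4\Z_2^2$ and $1, c_1, c_2$ are linearly independent over $\Q$, then \eqref{eq:model} defines a solution.
\end{lemma}
\begin{proof}
For $e = \pm 1$ and $y, z \in \F$, we have in $\F$ the identities
\begin{align}
	Q(e, e, e, e, -e, z) &= 2, \label{eq:Q1}\\
	Q(y, z, -e, -e, -e, -e) &= 2 + (y - e)(z - e), \label{eq:Q2}\\
	Q(e, e, e, e, e, e) &= 0. \label{eq:Q3}
\end{align}

We begin with the converse. The six forms in \eqref{eq:A} come in three pairs. Each pair has determinant $\pm 2$, and the three pairs reduce modulo $2$ to the three non-zero forms. On a vector of $\Z_2^2 \setminus 2\Z_2^2$, two of the pairs thus take odd values. The values of the third pair are even, but not both divisible by $4$. After scaling $v - c$ by a power of $2$, we see that five of the arguments in \eqref{eq:A} are $e, e, e, e, -e$ for some sign $e$. Hence \eqref{eq:A} follows from \eqref{eq:Q1}. The arguments in \eqref{eq:B} are the signs associated with the forms $L_{i,-1}, L_{i,1}, L_{i,0}, L_{i,2}, 2\alpha_{i'}, 2\alpha_{i''}$. In the coordinates $\xi = \alpha_i$ and $\zeta = 2\beta_i$, these are $\xi - \zeta$, $\xi + \zeta$, $\xi$, $\xi + 2\zeta$, and, in some order, $\zeta$ and $2\xi \pm \zeta$. So the same argument gives \eqref{eq:B}, and \eqref{eq:C} is clear.

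Consider now any solution. We construct vectors $c^N \in \Z^2$ for $N \ge 2$, with $c^{N+1} \equiv c^N \bmod 2^N$, such that \eqref{eq:model} holds with $c^N$ in place of $c$ whenever $\nu(t - L_{i,j} c^N) < N$. Their limit is then the required $c$. By \eqref{eq:C}, we may take $c^2 = 0$. In the inductive step we use only \eqref{eq:A} and \eqref{eq:B}, which are invariant under translations, so we may assume that $c^N = 0$. Let $e = (-1)^N$, and let
\[
	G_{i,j} = \{ \gamma \in \Z/2 : x_{i,j} \equiv e \text{ on } 2^N \gamma + 2^{N+1} \Z \}.
\]
We claim that if $\abs{j - j'} \in \{1, 2\}$, then
\begin{equation}\label{eq:alternative}
	\gamma \in G_{i,j} \quad \text{or} \quad \gamma + 1 \in G_{i,j'} \qquad \text{for each } \gamma \in \Z/2.
\end{equation}

It suffices to show that $x_{i,j}(t) = e$ or $x_{i,j'}(t') = e$ whenever $t, t' \in 2^N \Z$ and $\nu(t - t') = N$. Since $N \ge 2$, there is a $v \in \Z^2$ with $L_{i,j} v = t$ and $L_{i,j'} v = t'$. If $\abs{j - j'} = 1$, then $\nu(\beta_i v) = N - 1$ and $\nu(\alpha_i v) \ge N$, so all $L_{i',l} v$ with $i' \ne i$ have valuation $N - 1$. In an equation \eqref{eq:A} containing $x_{i,j}$ and $x_{i,j'}$, the other four arguments therefore equal $-e$. If $\abs{j - j'} = 2$, then $\nu(\beta_i v) = N - 2$ and $\nu(\alpha_i v) \ge N - 1$. The two remaining numbers $L_{i,l} v = t + 2(l - j)\beta_i v$ have valuation $N - 1$, while $\alpha_{i'} v$ and $\alpha_{i''} v$ have valuation $N - 2$. So the other four arguments in \eqref{eq:B} equal $-e$. In both cases, \eqref{eq:Q2} proves the claim.

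By \eqref{eq:alternative}, two sets $G_{i,j}$ and $G_{i,j+1}$ intersect if both are non-empty. Moreover, if some $G_{i,l}$ is empty, then $G_{i,j} = G_{i,j+1} = \Z/2$ for some $j$. Hence, for each $i$, we can choose $j_i$ and $\gamma_i \in G_{i,j_i} \cap G_{i,j_i+1}$. Every such choice satisfies
\begin{equation}\label{eq:parity}
	\gamma_1 + \gamma_2 + \gamma_3 = 1.
\end{equation}
Indeed, otherwise there is a $w \in \Z^2$ with $\alpha_i w \equiv \gamma_i \bmod 2$ for all $i$, and \eqref{eq:A} at $v = 2^N w$ contradicts \eqref{eq:Q3}.

By \eqref{eq:parity}, it never happens that $G_{i,j} = G_{i,j+1} = \Z/2$. Consequently no $G_{i,l}$ is empty, and one of $G_{i,0}$ and $G_{i,1}$ is a singleton $\{\gamma_i\}$. By \eqref{eq:alternative}, this $\gamma_i$ belongs to all four sets $G_{i,j}$. By \eqref{eq:parity}, there is a $w \in \Z^2$ with $\alpha_i w \equiv \gamma_i + 1 \bmod 2$ for all $i$. We let $c^{N+1} = 2^N w$. Then $\nu(t - L_{i,j} c^{N+1}) = N$ exactly when $t \in 2^N \gamma_i + 2^{N+1} \Z$, in which case $x_{i,j}(t) = e$. This completes the induction.
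\end{proof}

\subsection{Proof of Proposition \ref{prop:system}}

We write points of $\Z^4$ as $(v, w) \in \Z^2 \times \Z^2$. We take one copy of \eqref{eq:A}--\eqref{eq:C} in the variable $v$, and another copy, with new unknowns, in the variable $w$. For every state $s$ of $\cA$, we add an unknown function $Y_s(v_1, w_1)$.

A \emph{link from $s$ to $s'$} for the first counter consists of three new unknowns $Z_1, Z_2, Z_3 \colon \Z^2 \to \F$ and the two equations
\begin{gather}
	\det \begin{pmatrix}
		1 & 1 & 1\\
		x_{1,0}(v_1) & x_{2,0}(v_2) & x_{3,0}(v_1 + v_2)\\
		Y_{s'}(v_1, w_1) & Z_1(v_2, w_1) & Z_3(v_1 + v_2, w_1)
	\end{pmatrix} = 0, \label{eq:link1}\\
	\det \begin{pmatrix}
		1 & 1 & 1\\
		-x_{1,0}(v_1) & x_{3,-1}(v_2 - v_1) & x_{3,0}(v_1 + v_2)\\
		Y_{s}(v_1, w_1) & Z_2(v_2 - v_1, w_1) & Z_3(v_1 + v_2, w_1)
	\end{pmatrix} = 0. \label{eq:link2}
\end{gather}
Suppose that the instruction of $s$ refers to the first counter. If it is of type (a), we add a link from $s$ to $s'$. If it is of type (b), we add a link from $s'$ to $s$, and the equation $Y_s(v_1, w_1) = Y_{s''}(v_1, w_1)$ for odd $v_1$. Instructions for the second counter are treated in the same way, with the roles of $v$ and $w$ exchanged. Finally, we require that $Y_{s_*} \equiv 0$, and that $Y_{s_0}(v_1, w_1) = 1$ when $v_1$ and $w_1$ are odd.

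\begin{lemma}\label{lem:machine}
These equations have a solution if and only if $\cA$ never halts.
\end{lemma}
\begin{proof}
Suppose that $\cA$ never halts. Let $y(s, a, b)$ be $0$ if $\cA$ reaches $s_*$ from the configuration $(s, a, b)$, and $1$ otherwise. We fix $c$ as in the second part of Lemma \ref{lem:valuation}, use \eqref{eq:model} in both $v$ and $w$, and let
\[
	Y_s(v_1, w_1) = y\bigl(s, \nu(v_1 - c_1), \nu(w_1 - c_1)\bigr).
\]
Only the links need to be checked. If there is a link from $s$ to $s'$ for the first counter, then $y(s, a, b) = y(s', a + 1, b)$ for all $a$ and $b$. With $b = \nu(w_1 - c_1)$, we define $Z_l(Lv, w_1) = y(s', \nu(Lv - Lc), b)$, where $L$ is the form in the first argument of $Z_l$. Let $z = v - c$. Every column in \eqref{eq:link1} and \eqref{eq:link2} now has the form $(1, (-1)^a, y(s', a, b))$, where $a$ runs through the valuations of
\[
	z_1, \ z_2, \ z_1 + z_2 \qquad \text{and} \qquad 2z_1, \ z_2 - z_1, \ z_1 + z_2,
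\]
respectively. In each triple, the last number is the sum of the other two. Two of the valuations therefore agree, and the determinants vanish.

Conversely, consider a solution, and let $c$ and $c'$ be given by Lemma \ref{lem:valuation} for the variables $v$ and $w$. We call a configuration $(s, a, b)$ \emph{live} if $Y_s(v_1, w_1) = 1$ whenever $\nu(v_1 - c_1) = a$ and $\nu(w_1 - c_1') = b$. The initial configuration is live, and no configuration with the state $s_*$ is live. It thus suffices to show that the successor of a live configuration is live. This is clear when an instruction of type (b) finds its counter empty. By symmetry, it remains to show that, for a link from $s$ to $s'$ for the first counter, $(s, a, b)$ is live if and only if $(s', a + 1, b)$ is live.

We fix $w_1$ and write $z = v - c$. If $\nu(z_1) = \nu(z_1 + z_2) = a + 1$ and $\nu(z_2) = a + 2$, then the middle row of \eqref{eq:link1} is $\pm(1, -1, 1)$, and so
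\[
	Y_{s'}(v_1, w_1) = Z_3(v_1 + v_2, w_1).
\]
Similarly, if $\nu(2z_1) = \nu(z_1 + z_2) = a + 1$ and $\nu(z_2 - z_1) = a + 2$, then \eqref{eq:link2} gives
\[
	Y_s(v_1, w_1) = Z_3(v_1 + v_2, w_1).
\]
In both cases, every value of $v_1$ for which $z_1$ has the stated valuation occurs for some such $v$, and so does every value of $v_1 + v_2$ with $\nu(z_1 + z_2) = a + 1$. Hence each of the two configurations is live exactly when $Z_3(t, w_1) = 1$ for all $t$ and $w_1$ with $\nu(t - c_1 - c_2) = a + 1$ and $\nu(w_1 - c_1') = b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:system}]
We rewrite the above equations as a bilinear system. Each of them is imposed on a union of cosets of $\Gamma$. An unknown of the form $Z(Lv, L'w)$, which includes the $Y_s$, is assigned the plane $\ker L \times \ker L'$. An unknown of the form $x(Lv)$ is replaced by two unknowns $x^1$ and $x^2$, with the planes $\ker L \times \R(1, 0)$ and $\ker L \times \R(0, 1)$, and by the equation $x^1 = x^2$. This equation says exactly that both are the same function of $Lv$.

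The products involving such an $x$ are of the forms $x(Lv) \hat{x}(\hat{L}v)$ and $x(Lv) Z(\hat{L}v, w_1)$, where $L$ and $\hat{L}$ are linearly independent. We write them as $x^1 \hat{x}^2$ and $x^1 Z$, so that the two planes are transversal. The unknowns depending only on $w$ are treated symmetrically. Linear and constant terms become products once we add to $I_0$ indices with suitable transversal planes. The resulting system $\cS_\cA$ is equivalent to the original equations, so Lemma \ref{lem:machine} applies to it.

Finally, no $p \ge 1$ is a period of $x_{1,0}$. Indeed, if $\nu(t - c_1) = \nu(p) + 1$, then $x_{1,0}(t + p) = -x_{1,0}(t) \ne 0$ by \eqref{eq:model}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sect:main}

\subsection{From bilinear systems to finite complexes}

We next realize a bilinear system as the problem of finding a section.

\begin{prop}\label{prop:complex}
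There is an algorithm which assigns to every bilinear system $\cS$ a finite simplicial complex $X$ with $\dim X \le 5$ and a map $X \to \R^4/\Gamma$ inducing an isomorphism on $\pi_1$, such that the following conditions hold:
\begin{enumerate}[label=(\roman*)]
	\item \label{it:acyclic} $\tX$ has the rational homology of a point;
	\item \label{it:section} if $\cS$ has a solution, then the $4$-skeleton of $\tX$ has a Lipschitz section;
	\item \label{it:solution} if $\tX$ has asymptotic sections, then $\cS$ has a solution;
	\item \label{it:periodic} if some map $\R^4 \to \tX$ is equivariant for a subgroup of finite index in $\Gamma$, then $\cS$ has a periodic solution.
\end{enumerate}
\end{prop}

Let $Y$ be a finite complex with a map to $\R^4/\Gamma$ inducing an isomorphism on $\pi_1$. For an affine plane $P \subset \R^4$, we define
\[
	H^*_P(\tY) = \varinjlim_{r \to \infty} H^*\bigl(\tY, \{y : \dist(u(y), P) > r\}; \F\bigr).
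\]
If $P$ and $P'$ are transversal $2$-planes, then the cup product maps $H^2_P(\tY) \times H^2_{P'}(\tY)$ into the compactly supported cohomology $H^4_c(\tY; \F)$.

We give $\R^4$ the standard $\Z^4$-invariant triangulation with ordered simplices and vertex set $\Z^4$. We orient the planes $H_i$ of $\cS$. Intersection with a generic translate of $H_i$ defines a simplicial $2$-cocycle $\theta_i$ with values in $\F$. Its translate $\theta_{i,v}$ by $v \in \Z^4$ depends only on $i$ and $v + H_i$, and generates $H^2_{v + H_i}(\R^4) \cong \F$. If $H_i \cap H_j = \{0\}$, then $\theta_{i,v} \cup \theta_{j,v}$ has compact support, and its integral $\sigma_{ij} = \pm 1$ does not depend on $v$.

We say that $Y$ \emph{carries} $\cS$ if it is equipped with a $\Gamma$-equivariant family of classes $\xi_{i,v} \in H^2_{v + H_i}(\tY)$, depending only on $i$ and $v + H_i$, such that $\xi_{i,v} = u^* \theta_{i,v}$ for $i \in I_0$, and
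\begin{equation}\label{eq:relation}
	\sum_{i,j} c_{ij} \sigma_{ij} \, \xi_{i,v} \cup \xi_{j,v} = 0 \quad \text{in } H^4_c(\tY; \F)
\end{equation}
for each equation \eqref{eq:system} and each $v \in E$.

\begin{lemma}\label{lem:read}
If $Y$ carries $\cS$, then $Y$ satisfies conditions \ref{it:solution} and \ref{it:periodic} of Proposition \ref{prop:complex}.
\end{lemma}
\begin{proof}
For \ref{it:solution}, it suffices by compactness to solve the equations on an arbitrary finite set $V \subset \Z^4$. We fix a small $\eps > 0$, depending only on the angles between the planes $H_i$. Let $s \colon B \to \tY$, where $B = \overline{\B}{}^4_R$, be a late member of a sequence of asymptotic sections. For $v \in V$, let $O_{i,v}$ be the set of points of $B$ at distance more than $\eps R$ from $v + H_i$. The linear homotopy from the identity to $u \circ s$ keeps $O_{i,v}$ at distance at least $\eps R/2$ from this plane. Since $H^2(B, O_{i,v}; \F) \cong \F$ is generated by $\theta_{i,v}$, we may define $x_i(v)$ by
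\begin{equation}\label{eq:read}
	s^* \xi_{i,v} = x_i(v) \theta_{i,v}.
\end{equation}
This value depends only on $i$ and $v + H_i$, and by the linear homotopy, it equals $1$ for $i \in I_0$.

If $H_i$ and $H_j$ are transversal, then $O_{i,v} \cup O_{j,v}$ contains $B \setminus \B^4_{R/2}$. The map $s$ takes this set outside any compact set fixed in advance. Thus \eqref{eq:relation} pulls back to a relation in $H^4(B, B \setminus \B^4_{R/2}; \F) \cong \F$. In this group, $\theta_{i,v} \cup \theta_{j,v} = \sigma_{ij}$, so the relation is precisely \eqref{eq:system} at $v$.

For \ref{it:periodic}, note that $u \circ s$ is at bounded distance from the identity if $s$ is equivariant. Then \eqref{eq:read}, read in $H^2_{v + H_i}(\R^4)$, defines a periodic solution.
\end{proof}

\begin{lemma}\label{lem:X0}
One can compute from $\cS$ a finite complex $X_0$ with $\dim X_0 \le 4$ which carries $\cS$ and satisfies condition \ref{it:section} of Proposition \ref{prop:complex}.
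\end{lemma}
\begin{proof}
We fix an integer $\rho$ such that the cube $C_v = v + [-\rho, \rho]^4$ contains the supports of all the products $\theta_{i,v} \cup \theta_{j,v}$ with transversal planes. A \emph{labeling} of a simplex $\Delta$ of $\R^4$ consists of $2$-cocycles $\xi_{i,v}$ on $\Delta$, one for each $i$ and each plane $v + H_i$, and of $3$-cochains $\eta_{\epsilon,v}$ on $\Delta$, one for each equation $\epsilon$ and each $v$ in its coset $E$. All of them have values in $\F$, and we require that
\begin{itemize}
	\item $\xi_{i,v}$ vanishes on every face on which $\theta_{i,v}$ vanishes, and $\xi_{i,v} = \theta_{i,v}$ if $i \in I_0$;
	\item $\eta_{\epsilon,v}$ vanishes on every face not contained in $C_v$;
	\item $\delta \eta_{\epsilon,v} = \sum_{i,j} c_{ij} \sigma_{ij} \, \xi_{i,v} \cup \xi_{j,v}$, where $c_{ij}$ are the coefficients of $\epsilon$.
\end{itemize}
Since the planes $H_i$ are rational, only finitely many of the cochains can be non-zero on a given $\Delta$, and so $\Delta$ has finitely many labelings. Labelings restrict to faces. Hence the labeled simplices form a $\Delta$-complex $\tX_0$, with a free cocompact action of $\Gamma$ and an equivariant projection $u \colon \tX_0 \to \R^4$.

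The $1$-skeleton of $\tX_0$ is that of $\R^4$, and the labels $\xi_{i,v} = \theta_{i,v}$ lift the $2$-skeleton of $\R^4$. So $\tX_0$ is simply connected, and we let $X_0 = \tX_0/\Gamma$. The labels define global cocycles $\xi_{i,v}$ and compactly supported cochains $\eta_{\epsilon,v}$ on $\tX_0$, which show that $X_0$ carries $\cS$.

Given a solution, we let $\xi_{i,v} = x_i(v) \theta_{i,v}$ on $\R^4$. The $4$-cochain $\sum c_{ij} \sigma_{ij} \, \xi_{i,v} \cup \xi_{j,v}$ is supported in $C_v$, and has integral zero by \eqref{eq:system}. It is thus the coboundary of a cochain $\eta_{\epsilon,v}$ supported in $C_v$. These cochains label all simplices of $\R^4$ compatibly. This gives a simplicial right inverse of $u$, which is a Lipschitz section.
\end{proof}

We now wish to remove the rational homology of $\tX_0$. A cell is \emph{attached along a triple} if its attaching map is $g \circ h$, where $g$ is any map defined on $\S^m$, $m \ge 2$, and $h \colon \S^m \to \S^m$ has degree $3$.

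\begin{lemma}\label{lem:triple}
If $Y$ carries $\cS$, and $Y'$ is obtained from $Y$ by attaching a cell along a triple, then $Y'$ carries $\cS$.
\end{lemma}
\begin{proof}
The map to the aspherical space $\R^4/\Gamma$ extends to $Y'$. The groups $H^*_P(\tY', \tY)$ and $H^*_c(\tY', \tY; \F)$ are concentrated in degree $m + 1$. The coboundary $H^m_P(\tY) \to H^{m+1}_P(\tY', \tY)$ evaluates a class on the attaching maps, and so vanishes over $\F$. Hence the restriction $H^2_P(\tY') \to H^2_P(\tY)$ is an isomorphism. The classes $\xi_{i,v}$ thus extend uniquely, and therefore equivariantly, and $u^*\theta_{i,v}$ extends to $u^*\theta_{i,v}$.

If $m \ne 3$, then the restriction is injective on $H^4_c$, so \eqref{eq:relation} persists. If $m = 3$, let $Y''$ be obtained by attaching a $4$-cell along $g$. The classes extend uniquely also to $\tY''$, where the left side of \eqref{eq:relation} comes from $H^4_c(\tY'', \tY; \F)$. There is a map $Y' \to Y''$ which is the identity on $Y$ and has degree $3$ on the new cell. It induces zero on this relative group, and \eqref{eq:relation} follows for $Y'$.
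\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:complex}]
We attach finitely many cells along triples to $X_0$ so that \ref{it:acyclic} holds. The other conditions then follow from the three lemmas.

The group ring $\Q\Gamma$ is Noetherian, so the rational homology groups of the universal cover are finitely generated $\Q\Gamma$-modules at every stage. By the rational Hurewicz theorem, every class in the lowest non-zero reduced group has a non-zero multiple which is represented by a triple. We may hence kill $H_2$ by $3$-cells, and then $H_3$ by $4$-cells. The rational cellular chains of the universal cover now give an exact sequence
\[
	0 \to H_4 \to C_4 \to C_3 \to C_2 \to C_1 \to C_0 \to \Q \to 0,
\]
where the $C_l$ are finitely generated and free over $\Q\Gamma$. The module $\Q$ has a finite free resolution of length $4$, so $H_4$ is stably free by Schanuel's lemma. We make $H_4$ free by attaching $4$-cells along constant maps. We then attach $5$-cells along triples which represent a basis of $H_4$. The resulting universal cover is rationally acyclic.

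To obtain an algorithm, we subdivide $X_0$ into a simplicial complex, and enumerate all finite sequences of attachments of the above dimensions, using simplicial maps $g$ and $h$ and simplicial mapping cones. For each outcome, rational acyclicity is a question about a finite free complex over a Laurent polynomial ring, and is decidable by Gr\"obner bases. The search ends by simplicial approximation.
\end{proof}

\subsection{From finite complexes to manifolds}

We can now prove the main results, apart from Theorem \ref{thm:construction}.

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:construction}]
Let $X$ be the complex assigned to $\cS_\cA$ by Proposition \ref{prop:complex}. Since $2 \dim X < n + 1$, general position gives a PL embedding of $X$ into $(\R^4/\Gamma) \times \R^{n-3}$ which induces the given isomorphism on $\pi_1$. Let $W$ be a regular neighborhood of $X$, and let $M = M_\cA = \partial W$. These steps are effective if we use rational vertices and derived neighborhoods. By \cite{Hirsch}, $M$ has a compatible smooth structure, and it is clearly orientable. The set $W \setminus X$ deformation retracts to $M$, and $X$ has codimension at least $3$. So $M$ is connected, and the retraction $W \to X$ restricts to a map $r \colon M \to X$ which is an isomorphism on $\pi_1$.

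Let $q = n - 4$. The rational chains of $\tX$ and of $\R^4$ are finite free resolutions of $\Q$ over $\Q\Gamma$, and are thus chain homotopy equivalent over $\Q\Gamma$. Poincar\'e--Lefschetz duality hence gives
\[
	\widetilde{H}_l(\tM; \Q) \cong H_{l+1}(\widetilde{W}, \tM; \Q) \cong H^{n-l}_c(\tX; \Q) \cong H^{n-l}_c(\R^4; \Q).
\]
That is, $\tM$ has the rational homology of $\S^q$.

Suppose that $\cA$ never halts. Then the $4$-skeleton of $\tX$ has a Lipschitz section. Since $4 + \dim X < n + 1$, we can push the $4$-skeleton of $X$ off $X$ within $W$, and then into $M$. This gives a Lipschitz map from the $4$-skeleton to $M$ which respects the identifications of $\pi_1$ with $\Gamma$. Its lift commutes with $u$ up to a bounded error, so $\tM$ has a Lipschitz section. By Theorem \ref{thm:construction}, \ref{it:halt} implies \ref{it:bld}.

Clearly \ref{it:bld} implies \ref{it:qr} and \ref{it:gromov}, and \ref{it:qr} implies \ref{it:value}. If \ref{it:value} or \ref{it:gromov} holds, then $\tM$ has asymptotic sections by Theorem \ref{thm:obstruction}. Composing them with a lift of $r$, we get asymptotic sections of $\tX$. So $\cS_\cA$ has a solution, and \ref{it:halt} holds.

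Suppose that a map $\T^n \to M$ has non-zero degree. The image $\Gamma'$ of $\pi_1(\T^n)$ then has finite index in $\Gamma$. A splitting $\Gamma' \to \pi_1(\T^n)$ yields a map $\R^4/\Gamma' \to \T^n \to M \to X$, whose lift $\R^4 \to \tX$ is $\Gamma'$-equivariant. This gives a periodic solution of $\cS_\cA$, contrary to Proposition \ref{prop:system}.

It remains to find the rational equivalence. The spectral sequence of the covering gives $\Q \cong H_n(M; \Q) \cong H_4(\Gamma; H_q(\tM; \Q))$, so $\Gamma$ acts trivially on $H_q(\tM; \Q)$. As $q > 4$, it also shows that $H^q(M; \Q) \to H^q(\tM; \Q)$ is an isomorphism. Since $n \le 2q - 2$, some map $M \to \S^q$ is non-zero on $H^q(\,\cdot\,; \Q)$ by \cite{Serre}. Together with $M \to \R^4/\Gamma$, it gives a map to $\T^4 \times \S^q$ whose lift is a rational homology equivalence of simply connected spaces. This map is as required.
\end{proof}

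Theorem \ref{thm:undecidable} follows at once from Theorem \ref{thm:main} and Minsky's theorem.

\begin{proof}[Proof of Corollary \ref{cor:models}]
By simplicial approximation, we can enumerate the machines $\cA$ for which $M_\cA$ receives a map of non-zero degree from a member of the family. For each of them, $\tM_\cA$ has asymptotic sections by Theorem \ref{thm:obstruction}, and so $\cA$ never halts. By Minsky's theorem, some machine which never halts is missing from this list. Its manifold has the required properties.
\end{proof}

\section{Proof of Theorem \ref{thm:construction}}\label{sect:construction}

The following proposition contains the construction of branched coverings. We postpone its proof to Section \ref{sect:branched}.

\begin{prop}\label{prop:branched}
Let $M$ be a closed, connected, oriented Riemannian $n$-manifold with $\pi_1(M) \cong \Z^k$, where $n \ge 6$ and $1 \le k < n$. Let $\phi \colon \R^k \times \T^{n-k} \to \tM$ be a Lipschitz map for which $\abs{u(\phi(x, t)) - x}$ is bounded. If the proper map $\phi$ has non-zero degree, then $M$ is BLD-elliptic.
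\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:construction} assuming Proposition \ref{prop:branched}]
Let $q = n - k > k$. We have $\Q \cong H_n(M; \Q) \cong H_k(\Gamma; H_q(\tM; \Q))$, so $\Gamma$ acts trivially on $H_q(\tM; \Q)$. We fix a non-zero class $\beta \in H_q(\tM; \Q)$ which is represented by a map $\S^q \to \tM$. This map is a rational homotopy equivalence, and so $\pi_l(\tM)$ is a torsion group for $q < l < 2q - 1$.

We may assume that the Lipschitz section $s$ is simplicial, for a uniform subdivision $\mathcal{K}$ of the standard triangulation of $\R^k$ and a triangulation of $\tM$ lifted from $M$. By induction on $i$, we construct Lipschitz maps $\psi_i \colon \mathcal{K}^{(i)} \times \S^q \to \tM$ with three properties. First, $\psi_i(x, *) = s(x)$, where $*$ is a base point. Second, all the spheres over the vertices represent the same non-zero multiple of $\beta$. Third, the restrictions of $\psi_i$ to the sets $\Delta \times \S^q$, where $\Delta$ is a simplex, fall into finitely many types up to deck transformations. For $i = 0$, we choose one sphere at each vertex of $M$ and take its lifts.

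Suppose that $\psi_{i-1}$ is given, where $1 \le i \le k$, and let $\Delta$ be an $i$-simplex. After contracting $s\vert_\Delta$ to a point, we may view the restriction of $\psi_{i-1}$ to $\partial \Delta \times \S^q$ as a map from $\partial \Delta$ to the loop space $\Omega^q \tM$. The obstruction to extending it over $\Delta$ lies in $\pi_{i-1}(\Omega^q \tM) = \pi_{q+i-1}(\tM)$. It is a torsion element: for $i = 1$ by the second property, and for $i \ge 2$ since $q + i - 1 < 2q - 1$. By the third property, a single integer $m \ge 1$ annihilates the obstructions of all $\Delta$. Precomposition with a based map $\S^q \to \S^q$ of degree $m$ is the $m$th power map of $\Omega^q \tM$, and so multiplies the obstructions by $m$. After this precomposition, we choose one Lipschitz extension for each type of boundary data. This defines $\psi_i$.

The map $u \circ \psi_k$ is at bounded distance from the projection to $\R^k$. If $\theta$ generates $H^k_c(\R^k; \Q)$ and $\omega$ generates $H^q(\tM; \Q)$, it follows that $\psi_k^*(u^* \theta \cup \omega) \ne 0$. So $\psi_k$ has non-zero degree. We precompose it with a Lipschitz map $\T^q \to \S^q$ of degree one, and apply Proposition \ref{prop:branched}.
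\end{proof}

\section{Proof of Proposition \ref{prop:branched}}\label{sect:branched}

We give $\tM$ the lift of a smooth triangulation of $M$, and use the conventions of Section \ref{subsect:uniform}. A \emph{cylinder} is an oriented product of $\R^k$ and a flat $(n-k)$-torus, with a periodic triangulation. A \emph{cylinder with handles} is obtained from a cylinder by taking a connected sum with $\S^1 \times \S^{n-1}$ in each member of a uniform family of disjoint balls. Such a manifold has a projection to $\R^k$, defined up to a bounded error. A uniform map $F$ from it, or from a subpolyhedron of it, into $\tM$ is \emph{controlled} if $u \circ F$ is at bounded distance from this projection.

A PL map between oriented $n$-manifolds is \emph{positive} if, for some triangulation of the domain, it is an orientation-preserving embedding on each $n$-simplex. At interior points outside the $(n-2)$-skeleton, a positive map is a local homeomorphism. Its local index at an interior point $x$ is the number of preimages near $x$ of a generic point near the image of $x$. An interior point is \emph{regular} if the map is a local homeomorphism there, and otherwise it is a \emph{branch point}.

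Our goal is a controlled positive map defined on a cylinder.

\subsection{Spreading the singular values}

We first make the degree large compared to the singular part of each fiber.

\begin{lemma}\label{lem:spread}
There are a cylinder $N$, a controlled map $\phi \colon N \to \tM$ of degree $d$, and a uniform triangulation of $N$ such that $\phi$ embeds every simplex, and such that for every $y \in \tM$, at most $d - 3^n - 2n$ of the $n$-simplices $\sigma$ satisfy $y \in \phi(\sigma^{(n-2)})$.
\end{lemma}
\begin{proof}
By simplicial approximation and general position, we may assume that the given map is controlled and embeds every simplex. We call it $\phi_0$, and orient its domain so that its degree $d_0$ is positive. We may also assume that $S = \R^k \times \T^{n-k-1} \times \{0\}$ is a subcomplex. Let $\Lambda$ bound the number of $n$-simplices whose images contain a given point, let $Z$ be the image of the $(n-2)$-skeleton, and let $p = n\Lambda + 1$. By general position, there are uniform homeomorphisms $h_1, \dots, h_p$ of $\tM$, uniformly isotopic to the identity, such that no point lies in more than $n$ of the sets $h_i(Z)$.

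Cutting the domain along $S$ gives a slab $S \times [0, 1]$. For each $i$, we form a block of $m$ consecutive slabs, each mapped by $h_i \circ \phi_0$. We join the blocks cyclically by $p$ further slabs. On these, we use homotopies from $h_i \circ \phi_0\vert_S$ through $\phi_0\vert_S$ to $h_{i+1} \circ \phi_0\vert_S$, put in general position relative to their ends. We subdivide the first and last slab of each block so that the triangulations match. These choices do not depend on $m$.

The resulting map $\phi$ is properly homotopic to the composition of $\phi_0$ with a covering of degree $pm$, so $d = pmd_0$. The number of $n$-simplices $\sigma$ with $y \in \phi(\sigma^{(n-2)})$ is at most $nm\Lambda + C$, where $C$ does not depend on $m$. The claim follows for large $m$.
\end{proof}

\subsection{Removing the negative simplices}

We next make the map positive, at the cost of adding handles to the domain.

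\begin{lemma}\label{lem:positive}
There is a controlled positive map of degree $d \ge 3$ from a cylinder with handles to $\tM$.
\end{lemma}
\begin{proof}
Let $\phi$ be as in Lemma \ref{lem:spread}. For each $n$-simplex $\sigma$ on which $\phi$ reverses orientation, let the ball $D$ be a small regular neighborhood of $\phi(\sigma)$. We remove the interior of $\sigma$ from $N$, and attach the collar $D \setminus \intr \phi(\sigma)$ along $\partial \sigma$. We map the collar into $\tM$ by the inclusion. The new domain $N^*$ is $N$ with a uniform family of open balls removed, and the new map $F \colon N^* \to \tM$ is positive. We call the balls $D$ the \emph{poles}. Each boundary sphere of $N^*$ belongs to one pole $D$, and $F$ maps a collar of this sphere homeomorphically onto a collar of $\partial D$ in $D$.

We remove the poles one by one. At every stage, $N^*$ is a cylinder with handles and holes, the boundary is as just described, and the following conditions hold.
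\begin{enumerate}[label=(\alph*)]
	\item \label{it:count} A generic point $y$ has $d + \#\{\text{poles containing } y\}$ preimages.
	\item \label{it:branch} The branch set of $F$ consists of the original branch points, with their original indices, and of disjoint $(n-2)$-spheres of index $2$. The map $F$ embeds each sphere, and the images of any $l$ spheres intersect in dimension at most $n - l$.
\end{enumerate}
Initially \ref{it:count} holds since we replaced the chain $-\phi(\sigma)$ by $D - \phi(\sigma)$, and there are no spheres in \ref{it:branch}.

These conditions imply that every $y \in \tM$ has at least $3^n$ regular preimages. Indeed, we apply \ref{it:count} to a generic point near $y$, and discard its preimages near $\partial N^*$. This shows that the indices of the interior preimages of $y$ add up to $d + \#\{D : y \in \intr D\} \ge d$. The original branch points lie in the $(n-2)$-skeleton of $N$, and the index of each is at most the number of $n$-simplices containing it. So they contribute at most $d - 3^n - 2n$ to the sum. The spheres contribute at most $2n$.

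We now fix a pole, and choose a PL chart around it in which it is the cube $[0, 1]^n$. By compactness, there is a $\lambda > 0$ such that every box near the cube with diameter less than $\lambda$ has $3^n$ disjoint \emph{regular lifts}. By this we mean sets of regular points of the present domain which $F$ maps homeomorphically onto the box.

A pole $Q$ which is a box can be split in two as follows. Let a hyperplane $\{x_i = c\}$ cut $Q$ into boxes $Q_-$ and $Q_+$, and let $Q_\pm'$ be their closed $\eps$-neighborhoods in the maximum norm. Let $\Delta$ be the closed $(\eps/2)$-neighborhood of $Q_- \cap Q_+$ within the hyperplane. We slit disjoint copies of $Q_-'$ and $Q_+'$ along $\Delta$, and glue them crosswise. The result is the connected sum of two balls, and its natural map to $\tM$ is positive, with branch set $\partial \Delta$ of index $2$. In it, the copy of $Q_-$ in $Q_-'$ and the copy of $Q_+$ in $Q_+'$ form a regular lift of $Q$. We remove the interior of this lift, and attach the remaining sphere with three holes to the boundary sphere belonging to $Q$. This replaces the pole $Q$ by the poles $Q_-'$ and $Q_+'$. Condition \ref{it:count} persists. So does \ref{it:branch} for all but finitely many $c$, since a generic hyperplane $\{x_i = c\}$ lowers the dimension of each of the finitely many intersections of earlier spheres near $Q$.

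We take a grid on $[0, 1]^n$ with mesh much smaller than $\lambda$, and split repeatedly, using hyperplanes close to those of the grid and small values of $\eps$. This replaces our pole by boxes $Q_1, \dots, Q_J$, each in a small neighborhood of its own cube of the grid. Each box meets fewer than $3^n$ of the others. A regular lift of $Q_i$ meets at most one of the given lifts of $Q_j$, because $Q_i \cap Q_j$ is connected or empty. We can therefore choose pairwise disjoint regular lifts of $Q_1, \dots, Q_J$, one after another. For each $j$, we remove the interior of the lift of $Q_j$, and glue its boundary to the boundary sphere belonging to the pole $Q_j$. One side of the seam covers the inside of $Q_j$ and the other side covers the outside, so no branching is created. The pole has now disappeared, and \ref{it:count} and \ref{it:branch} still hold.

The whole step takes place over a small neighborhood of the pole. By the locality principle, we can thus remove all poles uniformly in finitely many rounds. It remains to identify the domain after a round. If we fill in all holes, then a step has replaced $J + 1$ disjoint balls by a sphere with $J + 1$ holes, compatibly with the orientations. These balls are at bounded distance from each other, since $F$ is controlled. Joining them by arcs in general position, we enclose them in one ball, so that the enclosing balls of a round form a disjoint uniform family. In its enclosing ball, a step is a connected sum with $J$ copies of $\S^1 \times \S^{n-1}$. After sliding the new summands a bounded distance off the old ones, we again have a cylinder with handles, and $F$ is still controlled.
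\end{proof}

\subsection{Removing the handles}

The last step is a surgery on the core of each handle. We realize it by changing the branch set near an arc in $\tM$, and we first need to find these arcs.

Let $F \colon N' \to \tM$ be a controlled positive map from a cylinder with handles. Let $Z \subset \tM$ be a uniform $(n-2)$-dimensional polyhedron outside of which $F$ is a covering. We call $z \in Z$ \emph{simple} if $Z$ is a locally flat $(n-2)$-manifold near $z$, and if over a small ball around $z$, the map $F$ consists of one double cover branched along $Z$ and of homeomorphisms. A \emph{lasso} is a loop in $\tM \setminus Z$ which follows a path to a point near an $(n-2)$-cell of $Z$, goes once around that cell, and returns along the same path. It is \emph{simple} if it goes around $Z$ at a simple point.

\begin{lemma}\label{lem:arcs}
If $F$ has degree at least $3$, then $F$ and $Z$ can be changed, keeping $N'$, so that the following holds. There is a uniform family of disjoint arcs $\alpha \subset \tM$, one for each handle, such that $\alpha$ meets $Z$ exactly in its two ends, these ends are simple, and two lifts of $\alpha$ form a circle which is homotopic to the core of the handle within a set of bounded diameter.
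\end{lemma}
\begin{proof}
We subdivide so that $F$ is simplicial. Let $\tau$ be an $(n-2)$-simplex of $\tM$ with barycenter $b$. Shrinking the star of $\tau$ towards $b$ gives a small ball which is a join $S_\tau * \delta_\tau$. Here $S_\tau \subset \tau$ is an $(n-3)$-sphere, and $\delta_\tau$ is a $2$-disk through $b$ transversal to $\tau$. These balls are pairwise disjoint. On each component of the preimage of such a ball, $F$ is the join of a homeomorphism onto $S_\tau$ and a map onto $\delta_\tau$ which is the cone over a covering of circles. We replace each cone by a PL branched covering of disks with the same boundary values and only branch points of index $2$. We do this so that all branch points over $\delta_\tau$ have distinct images $z \ne b$. Taking joins, we get a new controlled positive map, still denoted by $F$. Let $Z$ be the union of the $(n-2)$-skeleton and the cones $S_\tau * z$. The points of $(S_\tau * z) \setminus S_\tau$ are simple.

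Let $U \subset \tM$ be a connected union of open stars of vertices. By general position, a loop in $U \setminus Z$ which is null-homotopic in $U$ is a product of lassos in $U$. A lasso around $\tau$ inside $S_\tau$ has trivial monodromy. A lasso around $\tau$ outside $S_\tau$ is conjugate to $\partial \delta_\tau$ or its inverse, and so is a product of simple lassos and a lasso of the previous kind. Hence, up to lassos with trivial monodromy, every such loop is a product of simple lassos in $U$.

Let $C_0$ be the core of a handle. We choose $y_0 \notin Z$ near $F(C_0)$, and distinct preimages $a_1, a_2, a_3$ of $y_0$. In $N' \setminus F^{-1}(Z)$, we choose two paths $\beta$ and $\beta'$ from $a_1$ to $a_2$ for which $\beta' \beta^{-1}$ is freely homotopic to $C_0$, and a path $\beta''$ from $a_1$ to $a_3$. Since $F$ is controlled, the paths and the homotopy can be taken to have bounded diameter. The images of the three paths are loops. Since $\tM$ is simply connected and $M$ is compact, they are null-homotopic in a set $U$ as above of bounded diameter. We let $U$ also contain the image of the homotopy.

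Let $V$ be the component of $F^{-1}(U)$ containing $a_1$. Let $\widehat{V}$ be its universal cover with deck group $G$, and let $\Omega \subset \widehat{V}$ be the fiber over $y_0$. Loops in $U \setminus Z$ based at $y_0$ act on $\Omega$, and commute with the free action of $G$. A lasso with trivial monodromy for $F$ acts trivially. If a simple lasso acts non-trivially, then there are $\omega, \omega' \in \Omega$ in different $G$-orbits such that it exchanges $g\omega$ and $g\omega'$ for all $g \in G$, and fixes all other points. We define a $G$-invariant graph on $\Omega$ by letting $\omega \sim \omega'$ if some simple lasso in $U$ exchanges these distinct points. Conjugating one simple lasso by another shows that
\begin{equation}\label{eq:transitive}
	\omega \sim \omega' \sim \omega'' \text{ and } G\omega \ne G\omega'' \quad \text{imply} \quad \omega \sim \omega''.
\end{equation}

We lift $\beta$, $\beta'$, and $\beta''$ to $\widehat{V}$ from a common point $\hat{a}_1$, and call their endpoints $\hat{a}_2$, $\hat{a}_2'$, and $\hat{a}_3$. By the choice of $U$, these four points lie in one component of the graph. This component meets at least three orbits. We claim that any two of its points in different orbits are adjacent. Otherwise, let $\omega_0, \dots, \omega_l$ with $l \ge 2$ be a shortest path between two such points. By \eqref{eq:transitive}, it alternates between two orbits. Some edge joins one of these orbits to a third one. After translating it by $G$, we get a point $\omega$ in a third orbit with $\omega \sim \omega_0$ or $\omega \sim \omega_1$. Then \eqref{eq:transitive} gives $\omega \sim \omega_i$ for all $i$, and hence $\omega_0 \sim \omega_l$. This contradiction proves the claim.

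In particular, $\hat{a}_1 \sim \hat{a}_2$ and $\hat{a}_1 \sim \hat{a}_2'$. The corresponding lassos give paths $\alpha_1$ and $\alpha_2$ from $y_0$ to simple points. The lifts of $\alpha_1$ from $a_1$ and $a_2$ meet at a branch point, and together form a path homotopic to $\beta$ in $V$. The lifts of $\alpha_2$ similarly form a path homotopic to $\beta'$. Thus two lifts of $\alpha = \alpha_1^{-1} \alpha_2$ form a loop homotopic to $C_0$ in $V$. By general position, we can make the paths $\alpha$ into disjoint arcs, keeping their interiors off $Z$ and their ends simple. All choices are made over the bounded sets $U$, so the locality principle applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:branched}]
Let $F \colon N' \to \tM$ and the arcs $\alpha$ be given by Lemmas \ref{lem:positive} and \ref{lem:arcs}, where $N'$ is a cylinder $N$ with handles. For each handle, let $C$ be the circle over its arc. Since $n \ge 6$, general position lets us assume that the circles $C$ miss all the cores, and that each $C$ is joined to its core by an embedded annulus, with the annuli forming a disjoint uniform family.

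Let $B$ be a thin regular neighborhood of an arc $\alpha$. The pair $(B, B \cap Z)$ is a boundary connected sum of two unknotted ball pairs along disks which miss $Z$. We may thus identify it with $(D^2 \times D^{n-2}, \partial I \times D^{n-2})$, where $I \subset \intr D^2$ is a segment. The two meridians exchange the same two sheets. So the component $T$ of $F^{-1}(B)$ containing $C$ consists of two copies of $B$, slit along $I \times D^{n-2}$ and glued crosswise. It is a regular neighborhood of $C$.

Let $T'$ consist of two copies of $B$, slit only along $I \times (D^{n-2} \setminus \intr \frac{1}{2} D^{n-2})$ and glued crosswise. The projection $T' \to B$ is positive, and agrees with $T \to B$ near the boundary. We replace each $T$ by $T'$, and obtain a uniform positive map $F' \colon N'' \to \tM$.

We claim that $T' \cong D^2 \times \S^{n-2}$. Over $D^2 \times \frac{1}{4} D^{n-2}$, the manifold $T'$ consists of two copies of $D^2 \times D^{n-2}$. The rest of $B$ is $D^2 \times [\frac{1}{4}, 1] \times \S^{n-3}$. Over it, $T'$ is the product of $\S^{n-3}$ with the double cover of the $3$-ball $D^2 \times [\frac{1}{4}, 1]$ branched along an unknotted arc. This double cover is a $3$-ball, which we may identify with $D^2 \times [-1, 1]$ so that its ends are the two lifts of $D^2 \times \{\frac{1}{4}\}$. The claim follows.

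By the uniqueness of regular neighborhoods, a uniform homeomorphism of $N'$, supported near the annuli, takes each $T$ to a standard neighborhood of the corresponding core. Hence $N''$ is obtained from $N'$ by replacing each summand $\S^1 \times \S^{n-1}$ by a union of $\S^1 \times D^{n-1}$ and $D^2 \times \S^{n-2}$ along their boundaries. Whatever the gluing map is, this union is a simply connected homology sphere, by the theorems of van Kampen and Mayer--Vietoris. It is thus a PL sphere by the Poincar\'e conjecture in dimensions $n \ge 6$; see \cite{RS}. Only finitely many such summands occur up to simplicial isomorphism, so $N''$ is uniformly homeomorphic to $N$.

We have obtained a uniform positive map $N \to \tM$. Up to translations and deck transformations, it has only finitely many restrictions to $n$-simplices, and each is an orientation-preserving smooth embedding of a closed simplex. The map is hence Lipschitz, and its Jacobian is bounded below by a positive constant. Composing it with the coverings $\R^n \to N$ and $\tM \to M$ gives a BLD map $\R^n \to M$.
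\end{proof}

\end{document}
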